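\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\bG}{\mathbf G}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Real sums-of-squares formulas]{Real sums-of-squares formulas:\\ beyond Hurwitz--Radon and beyond topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma_\R(n)$ be the least $N$ such that $(x_1^2+\dots+x_n^2)(y_1^2+\dots+y_n^2)$ is a sum of $N$ squares of real bilinear forms. The Hurwitz--Radon identities give $\sigma_\R(n)=O(n^2/\log n)$, and topological obstructions give $\sigma_\R(n)\ge(2-o(1))n$. We prove that, for $n\ge2$,
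\[
\frac{n^{5/4}}{9(\ln(n+1))^{1/8}}\ \le\ \sigma_\R(n)\ \le\ 4n^2\,2^{-\frac12(\log_2n)^{1/4}}.
\]
The upper bound comes from explicit identities with coefficients in $\Z[1/2]$. The lower bound holds over every formally real field, and it also improves the bound $\Omega(n^{6/5})$ for integer coefficients.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{formula of type $[r,s,N]$} over a commutative ring $R$ is an identity
\begin{equation}\label{eq:sos}
(x_1^2+\dots+x_r^2)(y_1^2+\dots+y_s^2)=z_1^2+\dots+z_N^2,
\end{equation}
where each $z_k$ is a bilinear form in $x$ and $y$ with coefficients in $R$. Hurwitz asked in 1898 which types exist; see \cite{Sh} for the history. Let $\sigma_R(n)$ be the least $N$ for which a formula of type $[n,n,N]$ exists over $R$. We study its growth in the classical case $R=\R$, where trivially $n\le\sigma_\R(n)\le n^2$.

\subsection*{Previous constructions}
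Hurwitz and Radon \cite{Hu,Ra} determined the largest $r$ for which the type $[r,s,s]$ exists. It is about $2\log_2s$ when $s$ is a power of two. Adding up copies of these formulas gives $\sigma_\Z(n)=O(n^2/\log n)$.

Hrube\v s \cite{Hr} proved $\sigma_F(n)=O(n^{1.62})$ for $F=\C$ and for fields of positive characteristic. His construction does not apply over $\R$, and Zhang and Zhu \cite{ZZ} showed that the real and complex problems do differ. Over $\R$, the order $n^2/\log n$ has to my knowledge not been improved since the 1920s.

\subsection*{Previous obstructions}
The classical obstructions are topological. They include the Hopf--Stiefel condition and Atiyah's $K$-theoretic condition \cite{At,Yu}. Dugger and Isaksen \cite{DI1,DI2,DI3} and Xie \cite{Xi} extended such conditions to all fields of characteristic not $2$. Topological results of this kind give $\sigma_\R(n)\ge(2-o(1))n$; see \cite{Sh,HWY2}. They cannot give more, because they also obstruct nonsingular bilinear maps $\R^r\times\R^s\to\R^N$, and such maps exist for $N=r+s-1$.

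Hrube\v s, Wigderson and Yehudayoff \cite{HWY2} proved $\sigma_\Z(n)=\Omega(n^{6/5})$, using the combinatorial structure of formulas with integer coefficients. They also showed \cite{HWY1} that a lower bound $n^{1+\varepsilon}$ over $\C$, for the form in \eqref{eq:sos} or for any other explicit biquadratic form, implies exponential lower bounds for noncommutative circuits.

\subsection*{Results}

\begin{mainthm}\label{thm:A}
Let $\ell$ be a power of two and put $s=2^{\ell^2}$. For some positive integer $r\le2^{\ell^4}$ there is a formula of type $[r,s,rs/2^\ell]$ over $\Z[1/2]$. Consequently, for all $n\ge2$,
\[
\sigma_\R(n)\le\sigma_\Q(n)\le\sigma_{\Z[1/2]}(n)\le4n^2\,2^{-\frac12(\log_2n)^{1/4}}.
\]
\end{mainthm}

In particular $\sigma_\R(n)=o(n^2/\log^Cn)$ for every constant $C$, so the Hurwitz--Radon construction is far from optimal over $\R$ and over $\Q$.

\begin{mainthm}\label{thm:B}
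Suppose that a formula of type $[r,s,N]$, with $r\le s$, exists over a formally real field. Then
\begin{enumerate}
\item[(i)] $(rs)^3\le70N^5$;
\item[(ii)] $N\ge\frac19\,r^{3/4}s^{1/2}\,(\ln(1+r))^{-1/8}$.
\end{enumerate}
In particular $\sigma_\Z(n)\ge\sigma_\R(n)\ge n^{5/4-o(1)}$.
\end{mainthm}

For example, (i) excludes real formulas of type $[n,n,2n]$ for every $n>2240$. All the topological obstructions mentioned above vanish for these types.

According to \cite{NC}, Liu and Sra have very recently proved a lower bound for the sum-of-squares problem of \cite{HWY1} that is strong enough for the application to circuits. I have not seen their manuscripts. I do not know their exponent, or whether they treat \eqref{eq:sos} itself or another explicit biquadratic form. If they treat \eqref{eq:sos}, then superlinear growth is due to them, and the exponent in Theorem~\ref{thm:B} has to be compared with theirs. This does not affect Theorem~\ref{thm:A}.

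The two theorems do not determine the exponent of $\sigma_\R(n)$. In particular, whether $\sigma_\R(n)=O(n^{2-\varepsilon})$ for some $\varepsilon>0$ is left open.

\subsection*{Methods and credit}
For Theorem~\ref{thm:A} we start, as Hrube\v s does, with signed permutation matrices whose cross terms are either skew-symmetric or symmetric. The skew-symmetric terms are harmless, and the symmetric ones must be killed by orthogonality in an auxiliary space. Hrube\v s obtains this orthogonality from a bilinear form that need not be positive definite. We obtain it in a Euclidean space, from a family of $8\times8$ matrices that converts a quartic polynomial over $\F_2$ into a quadratic form. This allows us to square the ratio $rs/N$ repeatedly.

The $8\times8$ matrices are a variant of Mermin's three-qubit configuration \cite{Me}. Definition~\ref{def:system} is an instance of a quantum graph homomorphism \cite{MR}. That orthogonality over $\R$ can beat rank bounds over $\F_2$ was shown, in the setting of channel capacities, in \cite{LMMOR}.

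For Theorem~\ref{thm:B} we use the Gram matrix $G=I+B$ of the formula. It is positive semidefinite, and $B$ is skew-symmetric in each pair of indices. On suitable product vectors the top term $B^{\otimes3}$ of $G^{\otimes3}$ therefore vanishes. If $G$ has small rank, the Cauchy--Schwarz inequality shows that $G^{\otimes3}$ is larger on these vectors than the remaining terms allow. Partial transposition and realignment, used there, are standard operations in quantum information theory.

The two proofs are independent and self-contained.

\section{The construction}\label{sec:upper}

\subsection{From projections to formulas}
For $u=(\sigma,\tau)\in\F_2^k\times\F_2^k=\F_2^{2k}$, put $Q(u)=\sigma\cdot\tau\in\F_2$. Let $(e_z)_{z\in\F_2^k}$ be the standard basis of $\R^{2^k}$, and define a signed permutation matrix $E(u)$ by
\[
E(\sigma,\tau)e_z=(-1)^{\tau\cdot z}e_{z+\sigma}.
\]
Then
\begin{equation}\label{eq:pauli}
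E(\sigma,\tau)E(\sigma',\tau')=(-1)^{\tau\cdot\sigma'}E(\sigma+\sigma',\tau+\tau'),
\qquad E(u)^\top=(-1)^{Q(u)}E(u).
\end{equation}
Hence $E(u)^\top E(v)=\pm E(u+v)$ is skew-symmetric whenever $Q(u+v)=1$.

A \emph{resolution} of $\R^w$ is a finite family $(\Pi(u))_u$ of symmetric idempotent $w\times w$ matrices with entries in $\Z[1/2]$, such that $\sum_u\Pi(u)=I$ and $\Pi(u)\Pi(v)=0$ for $u\ne v$. Some of the matrices may be zero.

\begin{defn}\label{def:system}
A \emph{$(\lambda,k,w)$-system} consists of $\lambda$ resolutions $(\Pi_\alpha(u))_{u\in\F_2^{2k}}$ of $\R^w$, where $1\le\alpha\le\lambda$, such that
\[
\Pi_\alpha(u)\Pi_\beta(v)\ne0\quad\Longrightarrow\quad
Q(u+v)=\begin{cases}0&\text{if }\alpha=\beta,\\1&\text{if }\alpha\ne\beta.\end{cases}
\]
\end{defn}

\begin{lemma}\label{lem:formula}
A $(\lambda,k,w)$-system gives a formula of type $[\lambda w,2^k,2^kw]$ over $\Z[1/2]$.
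\end{lemma}

\begin{proof}
For $x=(x_1,\dots,x_\lambda)\in(\R^w)^\lambda$ and $y\in\R^{2^k}$, put
\[
z(x,y)=\sum_{\alpha,u}\Pi_\alpha(u)x_\alpha\otimes E(u)y\ \in\ \R^w\otimes\R^{2^k}.
\]
This map is bilinear and has coefficients in $\Z[1/2]$. We have
\[
|z(x,y)|^2=\sum_{\alpha,\beta,u,v}\ip{x_\alpha}{\Pi_\alpha(u)\Pi_\beta(v)x_\beta}\,\ip{y}{E(u)^\top E(v)y}.
\]
Every term with $\alpha\ne\beta$ vanishes, because either $\Pi_\alpha(u)\Pi_\beta(v)=0$ or $E(u)^\top E(v)$ is skew-symmetric. Among the terms with $\alpha=\beta$, only those with $u=v$ remain. Their sum is $\sum_{\alpha,u}\ip{x_\alpha}{\Pi_\alpha(u)x_\alpha}|y|^2=|x|^2|y|^2$.
\end{proof}

For $w=1$ this is a formula of Hurwitz--Radon type, so $\lambda=O(k)$. We will construct systems in which $\lambda$ is larger than any fixed power of $k+\log w$.

\subsection{Turning a quartic into a quadratic}

\begin{lemma}\label{lem:gadget}
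There are $8\times8$ signed permutation matrices $O_a(d)$, for $a,d\in\F_2^4$, such that
\[
O_a(d)O_a(d')=O_a(d+d'),\qquad O_{a+d}(d)=(-1)^{d_0d_1d_2d_3}\,O_a(d).
\]
\end{lemma}

\begin{proof}
Write $a=(a_0,\mathbf a)$ and $d=(d_0,\mathbf d)$ with $\mathbf a,\mathbf d\in\F_2^3$. Working over $\F_2$, with $\times$ the cross product, put
\begin{align*}
\sigma_a(d)&=a_0\mathbf d+d_0\mathbf a,&
f_a(d)&=a_0(a_1d_2d_3+a_2d_1d_3+a_3d_1d_2),\\
\tau_a(d)&=\mathbf a\times\mathbf d,&
l_a(d)&=\sum_{i=0}^3d_i\prod_{j\ne i}a_j,
\end{align*}
and define
\[
O_a(d)=(-1)^{f_a(d)+l_a(d)}\,E(\sigma_a(d),\tau_a(d)).
\]
The maps $\sigma_a,\tau_a,l_a$ are linear in $d$, and
\[
\tau_a(d)\cdot\sigma_a(d')=a_0\det(\mathbf a,\mathbf d,\mathbf d')=f_a(d+d')+f_a(d)+f_a(d').
\]
Together with \eqref{eq:pauli}, this gives the first identity.

For the second, note that $\sigma_{a+d}(d)=\sigma_a(d)$ and $\tau_{a+d}(d)=\tau_a(d)$. Let $c_j$ be the coefficient of $t^j$ in $\prod_{i=0}^3(a_i+td_i)$. Then
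\[
f_{a+d}(d)=(a_0+d_0)(a_1d_2d_3+a_2d_1d_3+a_3d_1d_2+3d_1d_2d_3)=f_a(d)+c_3+c_4.
\]
Also $l_a(d)=c_1$ and $l_{a+d}(d)=c_1+2c_2+3c_3+4c_4=l_a(d)+c_3$. So replacing $a$ by $a+d$ changes $f_a(d)+l_a(d)$ by $c_4=d_0d_1d_2d_3$.
\end{proof}

\begin{lemma}\label{lem:quartic}
Let $p\colon\F_2^\nu\to\F_2$ be a sum of $t$ nonconstant monomials of degree at most four. There are resolutions $(P_a(\xi))_{\xi\in\F_2^\nu}$ of $\R^{8^t}$, one for each $a\in\F_2^\nu$, such that
\[
P_a(\xi)P_b(\eta)\ne0\quad\Longrightarrow\quad(a+b)\cdot(\xi+\eta)=p(a+b).
\]
\end{lemma}

\begin{proof}
As a function on $\F_2^\nu$, each monomial is a product of four coordinates, with repetitions allowed. Let $\pi_j\colon\F_2^\nu\to\F_2^4$ be the linear map that lists these four coordinates for the $j$th monomial. Put $O^p_a(d)=\bigotimes_{j=1}^tO_{\pi_ja}(\pi_jd)$. By Lemma~\ref{lem:gadget}, the map $d\mapsto O^p_a(d)$ is an orthogonal representation of the group $\F_2^\nu$, and
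\[
O^p_{a+d}(d)=(-1)^{p(d)}O^p_a(d).
\]
The matrices $O_a^p(d)$ are orthogonal involutions, hence symmetric. So the projections onto their joint eigenspaces,
\[
P_a(\xi)=2^{-\nu}\sum_d(-1)^{\xi\cdot d}O^p_a(d),
\]
form a resolution. For $d=a+b$ we have
\begin{align*}
(-1)^{\eta\cdot d}P_a(\xi)P_b(\eta)&=P_a(\xi)O^p_b(d)P_b(\eta)\\
&=(-1)^{p(d)}P_a(\xi)O^p_a(d)P_b(\eta)=(-1)^{p(d)+\xi\cdot d}P_a(\xi)P_b(\eta),
\end{align*}
which proves the claim.
\end{proof}

\subsection{Squaring}

\begin{prop}\label{prop:square}
If there is a $(\lambda,k,w)$-system, then there is a $(\lambda^2,\,4k,\,8^{k^2+2k}w^2)$-system.
\end{prop}

\begin{proof}
On $\F_2^{4k}=\F_2^{2k}\times\F_2^{2k}$ consider
\[
p(d,d')=Q(d)+Q(d')+Q(d)Q(d').
\]
It vanishes exactly when $Q(d)=Q(d')=0$, and it is a sum of $k^2+2k$ monomials of degree two or four. Let $P_a(\xi)$ be given by Lemma~\ref{lem:quartic}. For a pair of indices $(\alpha,\alpha')$, and for $a=(u,u')\in\F_2^{4k}$ and $\xi\in\F_2^{4k}$, define
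\[
\widetilde\Pi_{(\alpha,\alpha')}(a,\xi)=\Pi_\alpha(u)\otimes\Pi_{\alpha'}(u')\otimes P_a(\xi).
\]
For fixed $(\alpha,\alpha')$ these matrices form a resolution indexed by $(a,\xi)\in\F_2^{8k}$. Indeed, distinct values of $a$ are orthogonal in the first two factors. For equal $a$, distinct values of $\xi$ are orthogonal in the third. Summing first over $\xi$ and then over $a$ gives $I$.

Suppose that $\widetilde\Pi_{(\alpha,\alpha')}(a,\xi)\,\widetilde\Pi_{(\beta,\beta')}(b,\eta)\ne0$, where $b=(v,v')$. The product in each of the three tensor factors is then nonzero. The third factor gives
\[
Q\big((a,\xi)+(b,\eta)\big)=(a+b)\cdot(\xi+\eta)=p(u+v,u'+v').
\]
By the first two factors, the right-hand side is zero exactly when $\alpha=\beta$ and $\alpha'=\beta'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We claim that for each power of two $\ell$ there is a $(2^\ell,\ell^2,w)$-system with $\log_2(2^\ell w)\le\ell^4$. For $\ell=1$, take $w=1$, $\Pi_1(0,0)=\Pi_2(1,1)=1$, and all other projections zero. Proposition~\ref{prop:square} passes from $\ell$ to $2\ell$, and the new dimension $\widetilde w$ satisfies
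\[
\log_2(2^{2\ell}\widetilde w)\le2\ell^4+3(\ell^4+2\ell^2)\le(2\ell)^4.
\]
This proves the claim. Lemma~\ref{lem:formula} now gives a formula of type $[r,s,rs/2^\ell]$ with $r=2^\ell w\le2^{\ell^4}$ and $s=2^{\ell^2}$.

Given $n\ge2$, let $\ell$ be the largest power of two with $\ell^4\le\log_2n$. Then $r,s\le n$ and $\ell>\frac12(\log_2n)^{1/4}$. Split the $n$ variables $x_i$ into $\lceil n/r\rceil$ blocks of size at most $r$, and the $n$ variables $y_j$ into $\lceil n/s\rceil$ blocks of size at most $s$. Apply the formula to each pair of blocks and add. The number of squares used is at most
\[
\frac{2n}{r}\cdot\frac{2n}{s}\cdot\frac{rs}{2^\ell}=4n^2\,2^{-\ell}.\qedhere
\]
\end{proof}

\section{An inequality for the Gram matrix}\label{sec:gram}

The existence of a formula of a given type is the solvability of a finite system of polynomial equations over $\Z$. By passing to a real closure and applying Tarski's transfer principle, we see that it suffices to prove Theorem~\ref{thm:B} over $\R$. From now on we fix a real formula of type $[r,s,N]$. We do not assume $r\le s$ until the last proof.

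\subsection{Notation}
Let $X=\R^r$, $Y=\R^s$ and $V=X\otimes Y$. The letters $i,j$ index coordinates of $X$, and $a,b$ index coordinates of $Y$. For matrices, $\ip AC=\tr(A^\top C)$, the associated norm is $\|\cdot\|_2$, and the operator norm is $\|\cdot\|$. We write $A\preceq C$ if $C-A$ is symmetric and positive semidefinite.

For a matrix $A=(A_{ia,jb})$ on $V$, define its \emph{partial transpose} $A^\Gamma$, its \emph{realignment} $\widehat A$ (an $r^2\times s^2$ matrix), and its \emph{partial traces} by
\[
A^\Gamma_{ia,jb}=A_{ib,ja},\quad \widehat A_{ij,ab}=A_{ia,jb},\quad
(\tr_YA)_{ij}=\sum_aA_{ia,ja},\quad(\tr_XA)_{ab}=\sum_iA_{ia,ib}.
\]
The map $A\mapsto A^\Gamma$ is an isometric involution that preserves symmetric matrices. Partial traces preserve the order $\preceq$.

The formula is a linear map $\phi\colon V\to\R^N$ with $|\phi(x\otimes y)|=|x||y|$. In particular $N\ge\max(r,s)$. Its Gram matrix $G=\phi^\top\phi$ is positive semidefinite of rank at most $N$. Comparing coefficients in \eqref{eq:sos} gives
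\begin{equation}\label{eq:basic}
G+G^\Gamma=2I.
\end{equation}
Thus $B=G-I$ satisfies $B_{ia,jb}=-B_{ib,ja}=-B_{ja,ib}$. Equivalently,
\begin{equation}\label{eq:skew}
B=\sum_\nu\omega_\nu\otimes\eta_\nu\quad\text{with all $\omega_\nu$ and $\eta_\nu$ skew-symmetric.}
\end{equation}
It follows that $\tr_YG=sI$ and $\tr_XG=rI$. Put
\[
m=rs=\tr G,\qquad\lambda=m/N,\qquad q=\tr G^2.
\]
Then $q=m+\|B\|_2^2\ge m$. Since $G$ has rank at most $N$, we also have
\begin{equation}\label{eq:q}
q\ge m^2/N=m\lambda.
\end{equation}

\subsection{Auxiliary estimates}
For $S\succeq0$ on $V$, define linear maps on $r\times r$ and $s\times s$ matrices, respectively, by
\[
\cL_S(U)=S^{1/2}(U\otimes I)S^{1/2},\qquad\cR_S(W)=S^{1/2}(I\otimes W)S^{1/2}.
\]
We regard them as matrices of sizes $m^2\times r^2$ and $m^2\times s^2$. Evaluating on matrix units gives
\begin{gather}
(\cL_S^\top\cL_S)_{ii',jj'}=\sum_{a,b}S_{ia,jb}S_{i'a,j'b},\qquad
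(\cR_S^\top\cR_S)_{aa',bb'}=\sum_{i,j}S_{ia,jb}S_{ia',jb'},\label{eq:LL}\\
(\cL_S^\top\cR_S)_{ii',aa'}=\sum_{j,b}S_{ib,ja}S_{ja',i'b},\qquad\text{that is,}\qquad
\cL_S^\top\cR_S=\widehat{(S^\Gamma)^2}.\label{eq:LR}
\end{gather}
Define
\begin{align*}
\mu(S)&=\max\big(r\,\|\tr_Y(S^2)\|,\ s\,\|\tr_X(S^2)\|\big),\\
h(S)&=\max\big(\|\cL_S\widehat G\|_2^2/s,\ \|\cR_S\widehat G^\top\|_2^2/r\big).
\end{align*}
Note that $\|S\|_2^2\le\mu(S)$. For symmetric matrices $E,F$ on $V$, define
\[
\Lambda(E,F)=\tr\big(\widehat E\,\widehat G^\top\widehat F\,\widehat G^\top\big)
=\sum E_{ia,i'a'}\,F_{jb,j'b'}\,G_{ib,i'b'}\,G_{ja,j'a'}.
\]
The form $\Lambda$ is symmetric and bilinear, and $\Lambda(I,F)=m\tr F$. If $E,F\succeq0$, then $\Lambda(E,F)\ge0$. Indeed, it is the inner product of the positive semidefinite matrices $G\otimes G$ and $E\otimes F$, with the two factors $Y$ interchanged in the latter.

\begin{lemma}\label{lem:aux}
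Let $S,T\succeq0$.
\begin{enumerate}
\item[(a)] $\|\cL_T\|^2\le\mu(T)/r$ and $\|\cR_T\|^2\le\mu(T)/s$. Hence $h(T)\le\mu(T)\,q/m$.
\item[(b)] If $S\preceq cT$ with $c>0$, then $h(S)\le c^2h(T)$.
\item[(c)] If $F=T^2$ or $F=(T^\Gamma)^2$, then $\Lambda((S^\Gamma)^2,F)\le h(S)\mu(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\bar U=U\otimes I$ and $\bar W=I\otimes W$. We have
\[
\|\bar UT\|_2^2=\tr\big(U^\top U\,\tr_Y(T^2)\big)\le\frac{\mu(T)}r\|U\|_2^2,
\]
and the same bound holds for $\|T\bar U\|_2^2$. The corresponding bounds for $\bar W$ hold with $s$ in place of $r$.

(a) Apply Cauchy--Schwarz to $\|\cL_T(U)\|_2^2=\ip{T\bar U}{\bar UT}$, and similarly for $\cR_T$. The last assertion follows because $\|\widehat G\|_2^2=q$.

(b) The trace of a product of two positive semidefinite matrices is nonnegative. Hence
\[
\|\cL_S(U)\|_2^2=\tr(\bar U^\top S\bar US)\le c\tr(\bar U^\top T\bar US)\le c^2\|\cL_T(U)\|_2^2.
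\]
Sum over the columns $U$ of $\widehat G$, and argue in the same way for $\cR$.

(c) In both cases $\|\widehat F\|\le\mu(T)/\sqrt m$. For $F=(T^\Gamma)^2$ this follows from \eqref{eq:LR} and (a). For $F=T^2$ it follows from
\[
\sum U_{ij}\widehat F_{ij,ab}W_{ab}=\tr(T\bar U\bar WT)\le\|T\bar U\|_2\|\bar WT\|_2.
\]
Now \eqref{eq:LR} gives
\begin{align*}
\Lambda((S^\Gamma)^2,F)&=\tr\big((\cR_S\widehat G^\top)\,\widehat F\,(\cL_S\widehat G)^\top\big)\\
&\le\|\cR_S\widehat G^\top\|_2\,\|\widehat F\|\,\|\cL_S\widehat G\|_2
\le\sqrt m\,h(S)\,\|\widehat F\|\le h(S)\mu(T).\qedhere
\end{align*}
\end{proof}

\subsection{The main inequality}
For a matrix $A$ on $X\otimes Y$, let $A'$ and $A''$ be the matrices on $X\otimes Y\otimes Y$ obtained by letting $A$ act on $X$ together with the first, respectively the second, copy of $Y$.

\begin{prop}\label{prop:main}
Let $S,T\succeq0$, and put $C=SG^\Gamma$ and $D=G^\Gamma T$. Then both numbers
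\[
\Theta_1=\tr\big(C^\Gamma G^\Gamma(D^\Gamma)^\top\big),\qquad
\Theta_2=\tr\big(S'D''G'(G^\Gamma)''\big)
\]
satisfy
\[
\Theta^2\le m^2\Big(2h(S)\mu(T)+\Lambda\big(S^2,(T^\Gamma)^2\big)\Big).
\]
\end{prop}

\begin{proof}
We work in $V^{\otimes4}$, with coordinates indexed by $(i_1a_1,i_2a_2,i_3a_3,i_4a_4)$. We call its four factors \emph{sites}. Let $G_k$ and $B_k$ denote $G$ and $B$ acting at site $k$, and put $B_J=\prod_{k\in J}B_k$. Then
\[
\bG:=G_1G_2G_3=\sum_{J\subseteq\{1,2,3\}}B_J
\]
is positive semidefinite. Define three vectors by their coordinates:
\[
u=S_{i_1a_4,i_3a_2}\,T_{i_4a_3,i_2a_1},\qquad
w_1=\delta_{i_1i_2}\delta_{i_3i_4}\delta_{a_1a_4}\delta_{a_2a_3},\qquad
w_2=\delta_{i_1i_2}\delta_{i_3i_4}\delta_{a_1a_3}\delta_{a_2a_4}.
\]
The proposition will follow from the Cauchy--Schwarz inequality
\begin{equation}\label{eq:CS}
\ip u{\bG w}^2\le\ip u{\bG u}\ip w{\bG w}\qquad(w=w_1,w_2).
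\end{equation}

\smallskip\noindent\emph{Step 1: $\ip u{\bG w_1}=\Theta_1$ and $\ip u{\bG w_2}=\Theta_2$.}
Summing over all repeated indices, we have
\begin{align*}
\ip u{\bG w_1}&=\sum S_{i_1a_4,i_3a_2}T_{i_4a_3,i_2a_1}\,G_{i_1a_1,ja_4}G_{i_2a_2,jb}G_{i_3a_3,i_4b},\\
\ip u{\bG w_2}&=\sum S_{i_1a_4,i_3a_2}T_{i_4a_3,i_2a_1}\,G_{i_1a_1,jb}G_{i_2a_2,ja_4}G_{i_3a_3,i_4b}.
\end{align*}
By the definitions of $C$ and $D$,
\[
\sum_{i_1,a_4}S_{i_1a_4,i_3a_2}G_{i_1a_1,ja_4}=C_{i_3a_2,ja_1},\qquad
\sum_{i_4,a_3}G_{i_3a_3,i_4b}T_{i_4a_3,i_2a_1}=D_{i_3b,i_2a_1}.
\]
Therefore
\begin{align*}
\ip u{\bG w_1}&=\sum C^\Gamma_{i_3a_1,ja_2}\,G^\Gamma_{ja_2,i_2b}\,D^\Gamma_{i_3a_1,i_2b}=\Theta_1,\\
\ip u{\bG w_2}&=\sum S_{i_1a_4,i_3a_2}\,D_{i_3b,i_2a_1}\,G_{i_2a_2,ja_4}\,G^\Gamma_{ja_1,i_1b}=\Theta_2.
\end{align*}

\smallskip\noindent\emph{Step 2: $\ip w{\bG w}=m^2$ for $w=w_1,w_2$.}
In each case the four Kronecker deltas join the four sites in a cycle. If $J\subseteq\{1,2,3\}$ is nonempty, then some delta joins a site in $J$ to a site outside $J$. Expand $B_J$ using \eqref{eq:skew}. In every term of $\ip w{B_Jw}$, that delta contributes the trace of a skew-symmetric matrix as a factor. Thus $\ip w{B_Jw}=0$, and $\ip w{\bG w}=|w|^2=r^2s^2$.

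\smallskip\noindent\emph{Step 3: the odd terms of $\ip u{\bG u}$ vanish.}
At each site, one of the two indices belongs to $S$ and the other to $T$. So $u=u_S\otimes u_T$ with respect to the decomposition
\[
V^{\otimes4}=(X_1\otimes Y_2\otimes X_3\otimes Y_4)\otimes(Y_1\otimes X_2\otimes Y_3\otimes X_4).
\]
By \eqref{eq:skew}, $B_J$ is a sum of terms $K\otimes L$ for this decomposition, where $K$ is a tensor product of $|J|$ skew-symmetric matrices and some identity matrices. If $|J|$ is odd, then $K$ is skew-symmetric, so $\ip{u_S}{Ku_S}=0$. Hence $\ip u{B_Ju}=0$ for odd $|J|$.

Put $g_{kl}=\ip u{G_kG_lu}$. Then $g_{kl}=|u|^2+\ip u{B_kB_lu}$, and so
\begin{equation}\label{eq:parity}
\ip u{\bG u}=g_{12}+g_{13}+g_{23}-2|u|^2\le g_{12}+g_{13}+g_{23}.
\end{equation}

\smallskip\noindent\emph{Step 4: the terms $g_{kl}$.}
Each $g_{kl}$ contains two copies of $S$ and two copies of $T$. We first sum over the indices at the two sites other than $k$ and $l$.

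In $g_{12}$, the sum over $i_3,a_4$ gives $((S^\Gamma)^2)_{i_1a_2,i_1'a_2'}$, and the sum over $i_4,a_3$ gives $(T^2)_{i_2a_1,i_2'a_1'}$. In $g_{23}$, the sum over $i_1,a_4$ gives $(S^2)_{i_3a_2,i_3'a_2'}$, and the sum over $i_4,a_1$ gives $((T^\Gamma)^2)_{i_2a_3,i_2'a_3'}$. Thus
\[
g_{12}=\Lambda\big((S^\Gamma)^2,T^2\big),\qquad g_{23}=\Lambda\big(S^2,(T^\Gamma)^2\big).
\]
In $g_{13}$, by \eqref{eq:LL}, the sum over $a_2,a_4$ gives $(\cL_S^\top\cL_S)_{i_1i_1',i_3i_3'}$, and the sum over $i_2,i_4$ gives $(\cR_T^\top\cR_T)_{a_3a_3',a_1a_1'}$. Thus
\[
g_{13}=\tr\big(\widehat G^\top\cL_S^\top\cL_S\,\widehat G\,\cR_T^\top\cR_T\big)=\|\cL_S\widehat G\,\cR_T^\top\|_2^2.
\]
Lemma~\ref{lem:aux}(c) gives $g_{12}\le h(S)\mu(T)$, and Lemma~\ref{lem:aux}(a) gives $g_{13}\le h(S)\mu(T)$. Substituting into \eqref{eq:parity} and \eqref{eq:CS} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:B}}

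We apply Proposition~\ref{prop:main} twice. The quantity $\Theta_1$ shows that $h$ is large when $N$ is small, and the quantity $\Theta_2$ bounds $h$ from above.

\subsection{The first application}
Let $P$ be the orthogonal projection onto the sum of the eigenspaces of $G$ with eigenvalue at least $\lambda/2$. Then $P^2=P\preceq(2/\lambda)G$. Taking partial traces, and using Lemma~\ref{lem:aux}(b), we get
\begin{equation}\label{eq:P}
\mu(P)\le2m/\lambda=2N,\qquad h(P)\le4h(G)/\lambda^2.
\end{equation}

\begin{lemma}\label{lem:first}
If $\lambda\ge48$, then $q^4\le35\,m^4N\,h(P)$.
\end{lemma}

\begin{proof}
Take $S=T=P$ in Proposition~\ref{prop:main}. By the symmetry of $\Lambda$ and Lemma~\ref{lem:aux}(c), we have $\Lambda(P^2,(P^\Gamma)^2)\le h(P)\mu(P)$. Hence
\begin{equation}\label{eq:theta1}
\Theta_1^2\le3m^2h(P)\mu(P)\le6m^2N\,h(P).
\end{equation}

Here $C=D=(2I-G)P$ is symmetric. Put $\beta=\tr((G-2I)^2P)$. Then
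\[
\|D^\Gamma\|_2^2=\|D\|_2^2=\beta,\qquad\tr(GD^\Gamma)=\tr(G^\Gamma D)=\beta.
\]
Cauchy--Schwarz, applied to $G^{1/2}$ and $G^{1/2}D^\Gamma$, gives $\beta^2\le m\tr(G(D^\Gamma)^2)$. Using \eqref{eq:basic}, we obtain
\[
-\Theta_1=\tr\big(G(D^\Gamma)^2\big)-2\beta\ge\beta\Big(\frac\beta m-2\Big).
\]

There are at most $N$ nonzero eigenvalues of $G$. So those below $\lambda/2$ contribute at most $N\lambda^2/4\le q/4$ to $q$, by \eqref{eq:q}. Also $q\ge48m$. Therefore
\[
\beta\ge\tr(G^2P)-4m\ge\tfrac34q-\tfrac1{12}q=\tfrac23q,
\qquad
-\Theta_1\ge\tfrac23q\cdot\big(\tfrac23-\tfrac1{24}\big)\frac qm=\frac{5q^2}{12m}.
\]
Combine this with \eqref{eq:theta1}, and note that $6\cdot144/25<35$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}(i)]
The assertion is equivalent to $\lambda^3\le70N^2$. Since $\lambda\le N$, it holds when $\lambda<48$. Suppose that $\lambda\ge48$. By Lemma~\ref{lem:aux}(a) and \eqref{eq:P}, $h(P)\le2Nq/m$. Lemma~\ref{lem:first} then gives $q^3\le70m^3N^2$, and \eqref{eq:q} finishes the proof.
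\end{proof}

\subsection{The second application}
From now on, put
\[
T=G(G+2I)^{-1}.
\]
Then $0\preceq T\preceq I$, and $G^\Gamma T=(2I-G)T=4T-G$.

\begin{lemma}\label{lem:second}
We have $h(G)\le\max\big(12q,\ 20\max(r,s)^2\mu(T)\big)$.
\end{lemma}

\begin{proof}
Write $h=h(G)$ and $\mu=\mu(T)$, and assume $h>12q$. The statement is unchanged by interchanging $X$ and $Y$. So we may assume that $\|\cL_G\widehat G\|_2^2=sh$.

Apply Proposition~\ref{prop:main} with $S=G$ and the present $T$. We have $G^2\preceq2(G-2I)^2+8I=2(G^\Gamma)^2+8I$. The positivity of $\Lambda$ and Lemma~\ref{lem:aux}(c) therefore give
\[
\Lambda\big(G^2,(T^\Gamma)^2\big)\le2h\mu+8m\|T\|_2^2\le(2h+8m)\mu\le3h\mu,
\]
where the last step uses $m\le q<h/12$. Thus
\begin{equation}\label{eq:theta2}
\Theta_2^2\le5m^2h\mu.
\end{equation}

To bound $\Theta_2$ from below, put $\cH(E,F)=\tr(G'E''G'F'')$. This bilinear form is nonnegative for $E,F\succeq0$, because $G'E''G'\succeq0$. Since $\tr_YG=sI$, we have
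\[
\cH(I,G)=\cH(G,I)=sq.
\]
Let $U_{ab}$ be the $r\times r$ matrix $(G_{ia,jb})_{i,j}$. These matrices are the columns of $\widehat G$, and $U_{ba}=U_{ab}^\top$. Hence
\[
\cH(G,G)=\sum_{a,b}\tr\big(G(U_{ab}\otimes I)G(U_{ab}^\top\otimes I)\big)=\|\cL_G\widehat G\|_2^2=sh.
\]
Using $0\preceq T\preceq I$, we conclude that
\[
\Theta_2=\cH(G-4T,\,G-2I)\ge\cH(G,G)-2\cH(G,I)-4\cH(I,G)=s(h-6q)\ge sh/2.
\]
With \eqref{eq:theta2} this gives $h\le20r^2\mu$.
\end{proof}

\begin{prop}\label{prop:dichotomy}
Every real formula of type $[r,s,N]$ satisfies at least one of the inequalities
\[
m^4\le2304\,N^6,\qquad m^6\le2800\,N^7\max(r,s)^2\mu(T).
\]
\end{prop}

\begin{proof}
If $\lambda<48$, then $m<48N$ and $m\le N^2$, and the first inequality follows. Otherwise, Lemma~\ref{lem:first} and \eqref{eq:P} give
\[
q^4\lambda^2\le140\,m^4N\,h(G).
\]
If $h(G)\le12q$, then \eqref{eq:q} yields $\lambda^5\le1680\,mN$, that is, $m^4\le1680N^6$. If $h(G)>12q$, then Lemma~\ref{lem:second} and \eqref{eq:q} yield $\lambda^6\le2800N\max(r,s)^2\mu(T)$, which is the second inequality.
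\end{proof}

\subsection{Passing to subspaces}
It remains to control $\mu(T)$. Restricting $\phi$ to $X_0\otimes Y_0$, for subspaces $X_0\subseteq X$ and $Y_0\subseteq Y$, gives a formula of type $[\dim X_0,\dim Y_0,N]$. Its Gram matrix is the compression of $G$ to $X_0\otimes Y_0$.

\begin{lemma}\label{lem:regular}
There are subspaces with $\dim X_0\ge r/2$ and $\dim Y_0\ge s/2$ such that the restricted formula satisfies $\mu(T)\le2N\ln(1+r)$. Here $T$ and $\mu$ are computed for the restricted formula.
\end{lemma}

\begin{proof}
Put $M=N\ln(1+r)$, and consider the potential $\Delta=\ln\det(I+G/2)$, which is nonnegative for every formula. For the original formula, concavity of the logarithm and $\lambda\le r$ give
\[
\Delta\le N\ln(1+\lambda/2)\le M.
\]

Let $v\in X$ be a unit vector, and let $T_v$ be the compression of $T$ to $v\otimes Y$. We have $(I+G/2)^{-1}=I-T$. By Jacobi's identity for complementary minors, replacing $X$ by $v^\perp$ changes $\Delta$ by
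\[
\ln\det(I-T_v)\le-\tr T_v=-\ip v{(\tr_YT)v}.
\]
So we can lower $\Delta$ by at least $\|\tr_YT\|$ by removing one dimension from $X$. Likewise, we can lower it by at least $\|\tr_XT\|$ by removing one dimension from $Y$.

Keep $r,s,M$ fixed at their original values. Perform the first operation whenever $\|\tr_YT\|>2M/r$, and the second whenever $\|\tr_XT\|>2M/s$, recomputing $G$ and $T$ after each step. Since $\Delta$ stays nonnegative, the first operation occurs fewer than $r/2$ times and the second fewer than $s/2$ times. When the process stops, $\|\tr_YT\|\le2M/r$ and $\|\tr_XT\|\le2M/s$. Since $T^2\preceq T$, this gives $\mu(T)\le2M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}(ii)]
Let $r\le s$. Take the subspaces from Lemma~\ref{lem:regular}, and put $m_0=\dim X_0\cdot\dim Y_0$. Then $rs/4\le m_0\le Ns$. Applied to the restricted formula, Proposition~\ref{prop:dichotomy} gives
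\[
m_0^6\le\max\big(2304\,N^8s^2,\ 5600\,N^8s^2\ln(1+r)\big)=5600\,N^8s^2\ln(1+r).
\]
Therefore
\[
r^6s^4\le4^6\cdot5600\,N^8\ln(1+r)\le(9N)^8\ln(1+r).
\]
Taking eighth roots completes the proof.
\end{proof}

\end{document}
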